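\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\calo}{\mathcal O}
\newcommand{\calq}{\mathcal Q}
\newcommand{\calc}{\mathcal C}
\newcommand{\calr}{\mathcal R}
\newcommand{\cals}{\mathcal S}
\newcommand{\calh}{\mathcal H}
\newcommand{\cali}{\mathcal I}
\newcommand{\calz}{\mathcal Z}
\newcommand{\calf}{\mathcal F}
\newcommand{\cala}{\mathcal A}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fO}{\mathfrak O}
\newcommand{\bc}{\mathbf c}
\newcommand{\bw}{\mathbf w}
\newcommand{\bfun}{\mathbf 1}
\newcommand{\vp}{\varpi}
\newcommand{\lam}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\wh}{\widehat}
\newcommand{\bs}{\backslash}
\newcommand{\X}{\mathrm X}
\newcommand{\T}{\mathrm T}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\GL}{GL}
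\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Orb}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title[The fundamental lemma for unitary Grassmannians]{The endoscopic fundamental lemma for unitary Grassmannians of arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We formulate and prove an endoscopic fundamental lemma for the symmetric spaces $\U(r+s)/\U(r)\times\U(s)$, for all $r$ and $s$, all spherical functions, and all non-archimedean local fields. The case of $r=s$ and the unit function, over $p$-adic fields with a restriction on $p$, is a theorem of Leslie. When $r\neq s$, the group acting on the endoscopic space has larger rank than the original group. The proof treats $s-r$ as an indeterminate and then uses the compatibility of endoscopy for unitary Lie algebras with the Fourier transform.
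\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

When the regular stabilizers in a relative trace formula have non-trivial Galois cohomology, the formula must be stabilized before it can be compared with another one. The main local requirement is a fundamental lemma, which expresses the $\ka$-orbital integrals of unramified test functions as stable orbital integrals on smaller spaces.

Leslie established such an identity for the space $\U(2n)/\U(n)\times\U(n)$ attached to unitary Friedberg--Jacquet periods. He treated its tangent space in \cite{Les25}. In \cite{Les22} he deduced by descent the fundamental lemma for the unit function on the space itself, over $p$-adic fields with $p>\max\{e+1,2\}$, where $e$ is the absolute ramification index. Since then, Leslie, Xiao and Zhang \cite{LXZ} have compared the stable orbital integrals on this space with orbital integrals for a general linear group. Hameister and Leslie \cite{HL} have proved the fundamental lemma for the unit function on the related space $\U(2n)/\Res_{E/F}\GL_n$ in large residue characteristic. Both spaces are quasi-split, so their regular stabilizers are tori.

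We extend the main theorem of \cite{Les22} to the whole family $\U(r+s)/\U(r)\times\U(s)$, most of whose members are not quasi-split. At the same time we allow an arbitrary spherical function and an arbitrary non-archimedean local field.

\subsection{Unitary Grassmannians}\label{ss:spaces}
Let $E/F$ be an unramified quadratic extension of non-archimedean local fields, with valuation $v$ and with $q$ elements in the residue field of $F$. Put $\eta(\al)=(-1)^{v(\al)}$ and $\|\al\|=(-q)^{-v(\al)}$. For a Hermitian space $V$, let $\eta(V)$ be the value of $\eta$ on a Gram determinant.

Fix two integers $d_1,d_2\geq0$, which we call the \emph{defects}, and put $d=d_1+d_2$. For $n\geq1$, let $W_i$ be a Hermitian space of dimension $n+d_i$ with a self-dual lattice $L_i$. Set
\[
W=W_1\oplus W_2,\quad L=L_1\oplus L_2,\quad G=\U(W),\quad H=\U(W_1)\times\U(W_2),\quad K=\U(L).
\]
Let $\calq_n$ be the set of non-degenerate $n$-dimensional subspaces $V\subset W$. It is the set of $F$-points of $\U(2n+d)/\U(n)\times\U(n+d)$. We study the action of $H$ on $\calq_n$. If $d_1=0$, then $H$ is the stabilizer of a point, and we have the usual action attached to a symmetric space. The setting of \cite{Les22} is $d_1=d_2=0$.

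For $V\in\calq_n$, let $A$ be the self-adjoint endomorphism of $V$ obtained by projecting orthogonally to $W_1$ and then back to $V$. Let $P$ be its characteristic polynomial. We call $V$ \emph{regular semi-simple} if $P$ is separable and $P(0)P(1)\neq0$. The stabilizer $H_V$ is then the product of a torus and two unitary groups in $d_1$ and $d_2$ variables.

Write $n=a+b$ with $a,b\geq1$. Let $\calc$ be the set of pairs $\bc=(P_a,P_b)$ of monic polynomials over $F$, of degrees $a$ and $b$, such that $P=P_aP_b$ is separable. Let $\calc^\circ\subset\calc$ be the subset where $P(0)P(1)\ne0$. Put $\rho(\bc)=\|\Res(P_a,P_b)\|$, where $\Res$ is the resultant. For $\bc\in\calc^\circ$, a subspace with polynomial $P$ splits as $V=V_a\oplus V_b$, with $V_b=\ker P_b(A)$. We define
\begin{equation}\label{eq:kappa}
\Orb^\ka(\bc,f)=\rho(\bc)\sum_V\eta(V_b)\,e(H_V)\int_{H_V\bs H}f(h^{-1}V)\,dh .
\end{equation}
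The sum is over the $H$-orbits with polynomial $P$, and $e(H_V)$ is the Kottwitz sign \cite{Kot}. Measures are fixed in Section \ref{ss:measures}. This is a $\ka$-orbital integral multiplied by a transfer factor.

The \emph{endoscopic space} is $\calq_a\times\calq_b$, where \emph{both factors have defects $(d_1,d_2)$}. For a function $f'$ on it, the stable orbital integral $\SO(\bc,f')$ is the analogous sum over the orbits with polynomials $(P_a,P_b)$, without the factors $\rho(\bc)$ and $\eta(V_b)$.

\subsection{Main result}
Let $\calh(\calq_n)$ be the space of compactly supported $K$-invariant functions on $\calq_n$. Its unit $\bfun_n$ is the characteristic function of the $V$ for which $V\cap L$ is self-dual. Let $\calr_n$ be the ring of Laurent polynomials in $z_1,\dots,z_n$ that are invariant under permutations and inversions of the variables. This is the representation ring of $\Sp_{2n}(\cc)$, and $\calr_n\subset\calr_a\otimes\calr_b$. In Section \ref{s:spherical} we construct a spherical transform
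\[
\calh(\calq_n)\xrightarrow{\ \sim\ }\calr_n,\qquad\phi\mapsto\wh\phi,\qquad\wh{\bfun}_n=1.
\]
For $d\leq1$ it is, up to normalization, the transform of Hironaka and Komori \cite{HK1,HK2,Hir16}.

\begin{Thm}\label{thm:main}
Let $F$ be any non-archimedean local field, and let $d_1,d_2\geq0$. For $\phi\in\calh(\calq_n)$, define $\phi^\ka\in\calh(\calq_a)\otimes\calh(\calq_b)$ by
\[
\wh{\phi^\ka}(z',z'')=\wh\phi(z',-z''),\qquad z'=(z_1,\dots,z_a),\quad z''=(z_{a+1},\dots,z_n).
\]
Then
\[
\Orb^\ka(\bc,\phi)=\SO(\bc,\phi^\ka)\qquad\text{for all }\bc\in\calc^\circ.
\]
In particular, $\bfun_n$ matches $\bfun_a\otimes\bfun_b$.
\end{Thm}

The transform is compatible with the Satake isomorphism, so the theorem contains the fundamental lemma for the spherical Hecke algebra of $G$. It also contains the main theorem of \cite{Les22}, including its vanishing statement (Remark \ref{rem:leslie}).

For $d>0$ the theorem appears to be new even for the unit function. Its shape also differs from that of the known cases. The endoscopic space is acted on by $\U(2a+d)\times\U(2b+d)$, whose absolute rank exceeds that of $G$ by $d$. It is therefore not one of the symmetric varieties for endoscopic groups of $G$ studied in \cite{Les24}. Remark \ref{rem:defect} explains why the defects cannot be shared between the two factors. We do not treat the smooth transfer of arbitrary test functions.

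\subsection{The proof of Theorem \ref{thm:main}}
Following the idea of Leslie's contraction map, we first integrate over $H$. The orbital integrals become orbital integrals for $\GL_n(E)$, acting on pairs of Hermitian matrices, of functions
\[
\Den(T_1;x_1)\Den(T_2;x_2)\varphi(T_1+T_2),\qquad x_i=(-q)^{-d_i}.
\]
Here $\Den$ is the normalized Siegel series. We prove the resulting identity with $x_1$ and $x_2$ as indeterminates.

Polynomial dependence on the dimension is classical for Siegel series. Its use here is that it removes all questions of convergence. For integral $d_i$ the functions above are singular along $\det T_i=0$, but each coefficient in $x_1,x_2$ is a Schwartz function. Waldspurger's theorem that endoscopic transfer commutes with the Fourier transform \cite{Wal97} thus applies coefficient by coefficient. It is the only deep result that we use.

From Fourier transforms and matrix inversion we build an operator that preserves matching and imitates the Fourier transform on $W^n$. On spherical transforms it is multiplication by the standard $\gamma$-factor of $\Sp_{2n}(\cc)$, whose coefficients generate $\calr_n$. The theorem then follows from the case of the unit. The method of generating a spherical algebra from the coefficients of a $\gamma$-factor was used by Mao and Wan \cite{MW} for Kloosterman integrals.

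\subsection{Outline}
Section \ref{s:prelim} fixes notation and recalls Siegel series. Section \ref{s:zeta} treats zeta integrals on Hermitian matrices, and Section \ref{s:spherical} constructs the spherical transform. Section \ref{s:endo} reduces Theorem \ref{thm:main} to a formal identity, Theorem \ref{thm:formal}. Section \ref{s:pairs} studies matching for pairs of Hermitian matrices and settles the unit. Section \ref{s:proof} completes the proof. The facts we need about unitary Lie algebras are in Appendix \ref{s:appendix}.

\section{Preliminaries}\label{s:prelim}

\subsection{Local fields and Hermitian spaces}
Let $\vp$ be a uniformizer of $F$, and put $|\al|=q^{-v(\al)}$ for $\al\in E^\times$. We fix a square root of $-q$ and use it to define half-integral powers of $\|\cdot\|$. For a square matrix or an endomorphism $T$, we write $v(T)$, $\eta(T)$, $|T|$ and $\|T\|$ for the values at $\det T$. The space of locally constant, compactly supported functions on $Y$ is $\cals(Y)$.

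Hermitian spaces are non-degenerate. There are two in each positive dimension, distinguished by $\eta(V)$. We call $V$ \emph{split} if $\eta(V)=1$, or equivalently if it contains a self-dual lattice. We give $E^n$ its standard form and denote adjoints by $*$. Thus $u^*u$ is the Gram matrix of $u\in W^n=\Hom(E^n,W)$. Let $\Herm(V)$ be the space of self-adjoint endomorphisms of $V$. For invertible $A\in\Herm(V)$, let $V^A$ be $V$ with the form $\langle A\,\cdot,\cdot\rangle$.

Put $\fh_n=\Herm(E^n)$. Let $\fh_n^+$ and $\X_n$ be the subsets of integral and of invertible matrices. The group $K_n=\GL_n(\calo_E)$ acts by $T\mapsto k^*Tk$. Every orbit contains a diagonal matrix, and the orbits on $\X_n$ are classified by their elementary divisors $\vp^{\lam_1},\dots,\vp^{\lam_n}$ with $\lam_1\geq\dots\geq\lam_n$ \cite{Jac62}. We call $\lam$ the \emph{type} of the matrix, or of the corresponding Hermitian lattice. We write $e_\lam$ for the characteristic function of the orbit, and $|\lam|=\sum\lam_i$. A \emph{partition} is a type with $\lam_n\geq0$.

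\subsection{Measures}\label{ss:measures}
On the unitary group of a split space, the stabilizer of a self-dual lattice has volume $1$. We transport this measure to the non-split form by an inner twisting. On a torus, the maximal compact subgroup has volume $1$. On the set $\Iso(E^n,V)$ of linear isomorphisms, $d^\times g$ gives each $K_n$-orbit volume $1$.

\subsection{Fourier transforms}
Fix a character $\psi$ of $F$ with conductor $\calo_F$. Fourier transforms are taken with self-dual measures. We use the pairing $\psi(\tr AB)$ on $\Herm(V)$, and the pairing $\psi(\Tr_{E/F}\tr u^*u')$ on $W^n$. The lattice $\fh_n^+$ is self-dual. Put $\psi_C(T)=\psi(\tr CT)$.

Let $W$ be any split space, of dimension $m$, with a self-dual lattice $L$. Weil's formula for the Fourier transform of a Gaussian \cite{Weil} reads
\begin{equation}\label{eq:weil}
\int\wh\Phi(u)\,\psi_B(u^*u)\,du=\|B\|^{-m}\int\Phi(u)\,\psi_{-B^{-1}}(u^*u)\,du
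\qquad(\Phi\in\cals(W^n),\ B\in\X_n).
\end{equation}
For $C\in\fh_n$, let $\nu(C)$ be the length of $(\calo_E^n+C\calo_E^n)/\calo_E^n$, and put $\Psi_C(u)=\bfun_{L^n}(u)\psi_C(u^*u)$.

\begin{Lem}\label{lem:gauss}
We have $\int\Psi_C=(-q)^{-m\nu(C)}$. There is $g_C\in\GL_n(E)$, independent of $L$, with $v(g_C)=\nu(C)$ and
\begin{equation}\label{eq:gauss}
\wh\Psi_C(u)=\|g_C\|^m\,\Psi_{-C}(ug_C).
\end{equation}
Moreover, for $B\in\X_n$,
\begin{equation}\label{eq:nu}
\nu(C-B^{-1})-v(B)=\nu(g_C^{-1}Bg_C^{*-1}-C)-\nu(C).
\end{equation}
\end{Lem}

\begin{proof}
For the first two claims we diagonalize $C$ by $K_n$ and so reduce to $n=1$. If $C\in\calo_F$, take $g_C=1$. Otherwise \eqref{eq:weil}, applied to $\bfun_L$, gives $\int\Psi_C=\|C\|^{-m}$. Since $\Psi_C$ is invariant under translation by $C^{-1}L$, its transform is supported on $CL$. Completing the square shows that it equals $\|C\|^{-m}\psi(-C^{-1}u^*u)$ there. So $g_C=C^{-1}$ works.

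Now apply \eqref{eq:weil} to $\Psi_C$ with $m=1$. By the first two claims, the two sides are $(-q)^{\nu(C)-\nu(g_C^{-1}Bg_C^{*-1}-C)}$ and $(-q)^{v(B)-\nu(C-B^{-1})}$. This gives \eqref{eq:nu}.
\end{proof}

\subsection{Siegel series}
Let $x$ be an indeterminate, and put
\[
\beta_n(x)=\prod_{i=1}^n\bigl(1-(-q)^{-i}x\bigr),\qquad
\sigma(B;x)=\beta_n(x)^{-1}\bigl((-q)^{-n}x\bigr)^{\nu(B)}.
\]
The coefficients of the power series $\sigma$ lie in $\cals(\fh_n)$. They are invariant under $K_n$ and under translation by $\fh_n^+$. They are even, because $-1$ is the norm of a unit. Define $\Den(T;x)$ to be the Fourier transform of $\sigma$, taken coefficient by coefficient. Its coefficients are $K_n$-invariant Schwartz functions supported on $\fh_n^+$. The next lemma is classical.

\begin{Lem}\label{lem:den}
Let $T\in\X_n$. Then $\beta_n(x)\Den(T;x)$ is a polynomial, and $\Den(T;x)=1$ if $T\in K_n$. Let $W$ be split of dimension $n+m$, with self-dual lattice $L$. If $u\in W^n$ has Gram matrix $T$, and $W_0$ is the orthogonal complement of its image, then
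\[
\int_{\U(W_0)\bs\U(W)}\bfun_{L^n}(h^{-1}u)\,dh=|T|^{-m}\Den\bigl(T;(-q)^{-m}\bigr).
\]
If there is no such $u$, the right-hand side vanishes.
\end{Lem}

\begin{proof}
For large $j$ the coset $T+\vp^j\fh_n^+$ lies in the $K_n$-orbit of $T$. Averaging over this coset gives
\begin{equation}\label{eq:denfinite}
\beta_n(x)\Den(T;x)=\int_{\vp^{-j}\fh_n^+}\bigl((-q)^{-n}x\bigr)^{\nu(B)}\psi_{-B}(T)\,dB,
\end{equation}
which is a polynomial. By Lemma \ref{lem:gauss}, its value at $x=(-q)^{-m}$ is the density at $T$ of the push-forward of $\bfun_{L^n}du$ under $u\mapsto u^*u$. For $T\in K_n$ this density is $\beta_n((-q)^{-m})$, by Hensel's lemma and the orders of the finite unitary groups. Since this holds for all $m$, we get $\Den(T;x)=1$.

In general the density is the volume, for the gauge form $du/dT$, of the integral points in the fibre over $T$. By Witt's theorem a non-empty fibre is $\U(W_0)\bs\U(W)$. Under $u\mapsto ug$ the form $du/dT$ is multiplied by $\det(g^*g)^m$. Over an algebraic closure these substitutions permute the fibres transitively. Hence $du/dT$ is a fixed multiple of $(\det T)^m$ times the quotient of the invariant forms on the two groups. The case $T=1$ determines the constant.
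\end{proof}

\section{Zeta integrals on Hermitian matrices}\label{s:zeta}

For $T\in\fh_n$, let $\Delta_i^+$ and $\Delta_i^-$ be its upper left and lower right minors of size $i$. Put
\[
p_i^+=\Delta_i^+/\Delta_{i-1}^+,\qquad p_i^-=\Delta^-_{n-i+1}/\Delta^-_{n-i}.
\]
Jacobi's identity gives $p_i^-(T)=p_i^+(T^{-1})^{-1}$. Let $f$ be a locally constant function on $\X_n$ with compact support on each set $\{v(T)=k\}$. Define
\begin{align*}
\zeta^+(f;w)&=\int f(T)\prod_{i=1}^n\|p_i^+\|^{i-n}|p_i^+|^{-1/2}w_i^{v(p_i^+)}\,dT,\\
\zeta^-(f;w)&=\int f(T)\prod_{i=1}^n\|p_i^-\|^{1-i}|p_i^-|^{-1/2}w_i^{v(p_i^-)}\,dT.
\end{align*}
We regard these as formal sums of monomials in $w_1^{\pm1},\dots,w_n^{\pm1}$. Each coefficient is a convergent integral, and such sums may be multiplied by Laurent polynomials. The part of total degree $k$ comes from $\{v(T)=k\}$. Put
\[
\ell(w)=\prod_{i}(1-q^{-1/2}w_i),\qquad \iota f(T)=\|T\|^{-n}f(-T^{-1}).
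\]
The Jacobian of inversion is $|T|^{-2n}$, so
\begin{equation}\label{eq:zetainv}
\zeta^-(\iota f;w^{-1})=\zeta^+(f;-w).
\end{equation}

The following is a formal version of a functional equation of Hironaka \cite{Hir98}. The inductive proof is modelled on Jacquet's inversion formula \cite{Jac03}.

\begin{Lem}\label{lem:FE}
For $f\in\cals(\fh_n)$ we have $\ell(w)\zeta^\pm(f;w)=\ell(w^{-1})\zeta^\mp(\wh f;w^{-1})$.
\end{Lem}

\begin{proof}
By Fourier inversion it suffices to treat the upper sign. For $n=1$ this is Tate's functional equation, in which both sides are Laurent polynomials. For $n>1$, $s\in F^\times$ and $B'\in\X_{n-1}$, define Schwartz functions on $\fh_{n-1}$ and on $F$ by
\[
f_s(T')=\int_{E^{n-1}}f\begin{pmatrix}s&y^*\\y&T'+ys^{-1}y^*\end{pmatrix}dy,\qquad
g_{B'}(s')=\int_{E^{n-1}}\wh f\begin{pmatrix}s'+y^*B'^{-1}y&y^*\\y&B'\end{pmatrix}dy.
\]
The value $\wh{f_s}(B')$ is the integral of a partial Fourier transform of $f$ against $\psi(-s^{-1}y^*B'y)$. Applying \eqref{eq:weil} in the variable $y$ gives
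\begin{equation}\label{eq:jacquet}
\wh{f_s}(B')=\|s\|^{n-1}\|B'\|^{-1}\,\wh{g_{B'}}(-s).
\end{equation}
The ratios $p_i^+$ of the first matrix are $s$ followed by those of $T'$. The ratios $p_i^-$ of the second are $s'$ followed by those of $B'$. With $w'=(w_2,\dots,w_n)$, we therefore have
\[
\zeta^+(f;w)=\int\|s\|^{1-n}|s|^{-1/2}w_1^{v(s)}\zeta^+(f_s;w')\,ds.
\]
Multiply by $\ell(w')$, apply the induction hypothesis to $f_s$, and insert \eqref{eq:jacquet}. The powers of $\|s\|$ cancel, and $\|B'\|^{-1}$ turns the weights of $\zeta^-$ in rank $n-1$ into those in rank $n$. The case $n=1$, applied to $g_{B'}$, finishes the proof. For each coefficient, $s$ and $B'$ stay in compact subsets of $F^\times$ and $\X_{n-1}$, so the integrals may be interchanged.
\end{proof}

If $f\in\cals(\X_n)$ is $K_n$-invariant and $\zeta^+(f;w)=r(w)\zeta^+(e_0;w)$, we say that $f$ \emph{has Hironaka transform $r$}; compare \cite{Hir99}. Such an $f$ is determined by $r$. Indeed, on matrices of type $\lam$ the valuation of $\Delta_j^+$ is at least $\lam_n+\dots+\lam_{n-j+1}$, with equality for all $j$ on a non-empty open set. So the series $\zeta^+(e_\lam)$ have distinct lexicographically lowest terms.

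\begin{Lem}\label{lem:dentransform}
The restriction of $\Den(T;x)$ to $\{v(T)=k\}$ has as its Hironaka transform the part of degree $k$ of $\ell(w)^{-1}\ell(-xw)^{-1}$.
\end{Lem}

\begin{proof}
Since $\nu(B^{-1})=\nu(B)+v(B)$, we have $\iota\sigma=x^{v(B)}\sigma$. So \eqref{eq:zetainv} gives $\zeta^-(\sigma;w^{-1})=\zeta^+(\sigma;-xw)$. Two applications of Lemma \ref{lem:FE} now yield
\[
\ell(w)\ell(-xw)\,\zeta^+(\Den;w)=\ell(w^{-1})\ell\bigl(-(xw)^{-1}\bigr)\,\zeta^-\bigl(\Den;-(xw)^{-1}\bigr).
\]
As $\Den$ is supported on $\fh_n^+$, the left side has only terms of total degree $\geq0$ in $w$, and the right side has only terms of total degree $\leq0$. Hence the left side equals its part of degree $0$. By Lemma \ref{lem:den}, that part is $\zeta^+(e_0;w)$.
\end{proof}

\section{The symmetric space and its spherical transform}\label{s:spherical}

We return to the notation of Section \ref{ss:spaces} and put $N=\dim W=2n+d$.

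\subsection{Spherical functions}
Choose coordinates $W=E^n\oplus W_0\oplus E^n$ and $L=\calo_E^n\oplus L_0\oplus\calo_E^n$ in which $u=(u_+,u_0,u_-)\in W^n$ has Gram matrix $u_+^*u_-+u_0^*u_0+u_-^*u_+$. Let $V(Z,Z_0)$ be the image of $(Z,Z_0,1)$, and let $Y=Z+Z^*+Z_0^*Z_0$ be its Gram matrix. The subspaces $V(Z,Z_0)$ with $Y$ invertible form a dense open subset of $\calq_n$. On it, $|Y|^{-N}dZ\,dZ_0$ is the restriction of a $G$-invariant measure.

For a partition $\lam$, let $\calq_{n,\lam}$ be the set of $V$ such that $V\cap L$ has type $\lam$. It contains $V(Z,0)$ when $Z$ is integral and $Y$ is diagonal with entries $\vp^{\lam_i}$. Two bases of saturated sublattices of $L$ with the same Gram matrix are conjugate under $K$, by Witt's theorem over the residue field and Hensel's lemma. Thus the sets $\calq_{n,\lam}$ are the $K$-orbits. The functions
\[
\phi_\lam(V)=\|\vp\|^{N|\lam|/2}\cdot\#\{\text{lattices }M\subset V\cap L\text{ of type }\lam\}
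\]
are triangular in the characteristic functions of the orbits, when these are ordered by $|\lam|$. They therefore form a basis of $\calh(\calq_n)$, and $\phi_0=\bfun_n$.

For $\phi\in\cals(\calq_n)$, define the formal sum
\[
\calz(\phi)=\int\phi\bigl(V(Z,Z_0)\bigr)\,\|Y\|^{-N/2}\prod_i\|p_i^-(Y)\|^{1-i}|p_i^-(Y)|^{-1/2}z_i^{-v(p_i^-(Y))}\,dZ\,dZ_0 .
\]
A point contributes to $z^\mu$ when $\mu_1+\dots+\mu_j=v(\Delta_j^+(Y^{-1}))$ for all $j$. If $u$ is a basis of $V\cap L$, then $Y^{-1}=u_-(u^*u)^{-1}u_-^*$. On $\calq_{n,\lam}$ we therefore have
\begin{equation}\label{eq:triangular}
\mu_1+\dots+\mu_j\geq-(\lam_1+\dots+\lam_j),
\end{equation}
with equality for all $j$ near the point $V(Z,0)$ above. So $\calz(\phi)$ lies in the integral domain of series whose exponents have partial sums bounded below. We define the \emph{spherical transform} of $\phi\in\calh(\calq_n)$ by
\[
\wh\phi=\calz(\phi)/\calz(\bfun_n),\qquad\text{and put}\quad S_\lam=\wh\phi_\lam .
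\]

\subsection{A functional equation}
For $\Phi\in\cals(W^n)$, set
\[
\Phi^\natural(V;t)=\int_{\Iso(E^n,V)}\Phi(u)\,\|u^*u\|^{N/2}\,t^{v(u^*u)}\,d^\times u .
\]
This is a Laurent series in $t$ with coefficients in $\cals(\calq_n)$. Put
\[
D(t)=\ell(tz)\ell(t/z)=\prod_i(1-q^{-1/2}tz_i)(1-q^{-1/2}tz_i^{-1}).
\]

\begin{Prop}\label{prop:FE}
For every $\Phi\in\cals(W^n)$ we have $D(t)\,\calz(\wh\Phi^\natural)(t)=D(t^{-1})\,\calz(\Phi^\natural)(t^{-1})$.
\end{Prop}

\begin{proof}
The map $(Z,Z_0)\mapsto Y$ is a submersion. Let $f_j\in\cals(\fh_n)$ be the density of the push-forward of
\[
\Bigl(\int_{v(g)=j}\Phi(Zg,Z_0g,g)\|g\|^N\,d^\times g\Bigr)\,dZ\,dZ_0 .
\]
By the definitions, $\calz(\Phi^\natural)=\sum_jt^{2j}\zeta^-(f_j;t/z)$. Lemma \ref{lem:FE} gives
\[
D(t)\calz(\Phi^\natural)=\ell(tz)\ell(z/t)\,\calz'_\Phi(t),\qquad\calz'_\Phi(t)=\sum_jt^{2j}\zeta^+(\wh{f_j};z/t).
\]
It thus suffices to show that $\calz'_{\wh\Phi}(t)=\calz'_\Phi(t^{-1})$.

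Let $\Phi^\dagger$ be the Fourier transform of $\Phi$ in the variable $u_+\in(E^n)^n$, and put
\[
\Theta_\Phi(g,B)=\|g\|^{-d}\int\Phi^\dagger(gB,u_0,g)\,\psi_B(u_0^*u_0)\,du_0 .
\]
Substituting $u_+=Zg$ and $u_0=Z_0g$, we find
\[
\wh{f_j}(\Xi)=\int_{v(g)=j}\Theta_\Phi(g,g^{-1}\Xi g^{*-1})\,d^\times g .
\]
So $\calz'_\Phi$ is the integral over $(g,\Xi)$ of $\Theta_\Phi(g,g^{-1}\Xi g^{*-1})\,t^{2v(g)-v(\Xi)}$ against a function of $\Xi$ that is even and does not involve $t$.

By Fourier inversion, $(\wh\Phi)^\dagger(y,\cdot\,,g)$ is the Fourier transform on $W_0^n$ of $\Phi^\dagger(g,\cdot\,,-y)$. Hence \eqref{eq:weil} gives
\[
\Theta_{\wh\Phi}(g,B)=\Theta_\Phi(-gB,-B^{-1}).
\]
In the variables $(g,\Xi)$, this is the substitution $(g,\Xi)\mapsto(-\Xi g^{*-1},-\Xi)$. It preserves the measure and changes the sign of $2v(g)-v(\Xi)$, as required.
\end{proof}

\subsection{The Satake isomorphism}
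Let $\varphi$ be a locally constant function on $\fh_n^+$, and let $\langle\varphi\rangle_\mu$ be its mean over the matrices of type $\mu$. The function $\Phi_\varphi(u)=\bfun_{L^n}(u)\varphi(u^*u)$ satisfies
\[
\Phi_\varphi^\natural=\sum_\mu\langle\varphi\rangle_\mu\,t^{|\mu|}\phi_\mu .
\]
For a partition $\lam$, write $e_\lam=\sum_Cm_\lam(C)\psi_C$ on $\fh_n^+$, where $C$ runs over $\vp^{-\lam_1-1}\fh_n^+/\fh_n^+$. Put
\begin{equation}\label{eq:Gamma}
\Gamma_{\lam\mu}(t)=\sum_Cm_\lam(C)\,\langle\psi_{-C}\rangle_\mu\,t^{|\lam|+|\mu|-2\nu(C)} .
\end{equation}
These Laurent polynomials do not depend on the defects. For fixed $\lam$, each power of $t$ occurs for only finitely many $\mu$. Finally, define $\gamma_j\in\calr_n$ by the expansion at $t=0$ of
\begin{equation}\label{eq:gamma}
\gamma(t)=\sum_j\gamma_jt^j=\frac{D(t^{-1})}{D(t)}
=q^{-n}t^{-2n}\exp\Bigl(\sum_{k\geq1}\frac{q^{-k/2}-q^{k/2}}{k}\,t^k\sum_i(z_i^k+z_i^{-k})\Bigr).
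\end{equation}
The last expression shows that the $\gamma_j$ generate the algebra $\calr_n$, and that $\gamma_j(-z)=(-1)^j\gamma_j(z)$.

\begin{Prop}\label{prop:satake}
The spherical transform is a linear isomorphism $\calh(\calq_n)\to\calr_n$. It takes multiplication by $\eta(V)$ to the substitution $z\mapsto-z$. The polynomials $S_\lam$ do not depend on the defects, and they satisfy
\begin{equation}\label{eq:eigen}
S_\lam(-z)=(-1)^{|\lam|}S_\lam(z),\qquad\sum_\mu\Gamma_{\lam\mu}(t)S_\mu=\gamma(t)S_\lam .
\end{equation}
\end{Prop}

\begin{proof}
By \eqref{eq:gauss} we have $\wh\Psi_C^\natural=t^{-2\nu(C)}\Psi_{-C}^\natural$. So for $\Phi=\Phi_{e_\lam}$,
\[
\Phi^\natural=t^{|\lam|}\phi_\lam,\qquad\wh\Phi^\natural=t^{-|\lam|}\sum_\mu\Gamma_{\lam\mu}(t)\phi_\mu .
\]
Proposition \ref{prop:FE} gives the second identity of \eqref{eq:eigen}. The image of the transform is therefore stable under multiplication by every $\gamma_j$. It contains $1$, so it contains $\calr_n$.

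By \eqref{eq:triangular}, the lexicographically lowest term of $\calz(\bfun_{\calq_{n,\lam}})$ is a non-zero multiple of $z^{-\lam}$. So the transform is injective. The sum of the monomials in the orbit of $z^{\lam}$, under permutations and inversions, also has lowest term $z^{-\lam}$. Its preimage is thus a non-zero multiple of $\bfun_{\calq_{n,\lam}}$ plus terms with lexicographically smaller partitions. These preimages span $\calh(\calq_n)$, so the image is exactly $\calr_n$.

The claims about $z\mapsto-z$ hold because $\eta(V)=\eta(Y)$, and $\eta(V)=(-1)^{|\lam|}$ on the support of $\phi_\lam$. Finally, the bases $(S_\lam)$ for two choices of defects differ by a linear automorphism of $\calr_n$. It fixes $1$, and by \eqref{eq:eigen} it commutes with every $\gamma_j$. Hence it is the identity.
\end{proof}

\begin{Rem}\label{rem:hecke}
The functional $\calz$ transforms by a character under a parabolic subgroup with Levi factor $(E^\times)^n\times\U(W_0)$. By the Iwasawa decomposition, $\wh{h*\phi}=\omega_z(h)\wh\phi$ for every $h$ in the spherical Hecke algebra of $G$. Here $\omega_z(h)$ is the eigenvalue of $h$ in the normalized induction of the unramified characters $\vp\mapsto(-1)^dz_i^2$ and the trivial representation of $\U(W_0)$. So Theorem \ref{thm:main} says in particular that $h*\bfun_n$ matches $h'*(\bfun_a\otimes\bfun_b)$ whenever $\omega_{(z',z'')}(h)=(\omega_{z'}\otimes\omega_{z''})(h')$.
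\end{Rem}

\section{Relative endoscopy}\label{s:endo}

\subsection{Orbits}
For $\bc\in\calc$, let $\calo(\bc)$ be the finite set of isomorphism classes of pairs $(V,A)$, where $V$ is a Hermitian space and $A\in\Herm(V)$ has characteristic polynomial $P$. Let $\T_A$ be the centralizer of $A$ in $\U(V)$; it is a torus. The decomposition $V=V_a\oplus V_b$ identifies $\calo(\bc)$ with the set of couples $((V_a,A_a),(V_b,A_b))$, and $\T_A=\T_{A_a}\times\T_{A_b}$.

By Witt's theorem, the $H$-orbit of a regular semi-simple $V\in\calq_n$ is determined by the class of $(V,A)$. A class occurs exactly when $V^A$ embeds in $W_1$ and $V^{1-A}$ embeds in $W_2$. Let $W_{i,0}\subset W_i$ be the orthogonal complement of the projection of $V$. Then
\begin{equation}\label{eq:stab}
H_V=\T_A\times\U(W_{1,0})\times\U(W_{2,0}),\qquad e(H_V)=\eta(W_{1,0})^{d_1-1}\eta(W_{2,0})^{d_2-1}.
\end{equation}

\medskip\noindent\textbf{Convention.} From now on, every construction in rank $n$ has an \emph{endoscopic version}, which is the product of the constructions in ranks $a$ and $b$. In it, $g=(g_a,g_b)$ and $T=(T_a,T_b)$. We read $v(T)$ as $v(T_a)+v(T_b)$, and $\|T\|^n$ as $\|T_a\|^a\|T_b\|^b$. Sums over $\calo(\bc)$ keep the sign $\eta(V_b)$. Functions on the endoscopic side carry a prime.

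\subsection{Interpolation in the defects}
Let $x_1^{1/2}$ and $x_2^{1/2}$ be indeterminates, and put $\chi=x_1^{1/2}x_2^{1/2}$. For $f\in\cals(\fh_n^2)$ and $\bc\in\calc^\circ$, define a Laurent series in $t$ by
\[
I(\bc,f;t)=\sum_{\calo(\bc)}\eta(V_b)\int_{\T_A\bs\Iso(E^n,V)}f\bigl(g^*Ag,\,g^*(1-A)g\bigr)\,\|g^*g\|^n\,(t/\chi)^{v(g^*g)}\,d^\times g .
\]
Regular semi-simple orbits are closed, so each coefficient is a finite sum. For $\varphi$ locally constant on $\fh_n^+$, put
\[
f_\varphi(T_1,T_2)=\Den(T_1;x_1)\Den(T_2;x_2)\,\varphi(T_1+T_2).
\]
This is a power series in $x_1,x_2$ with coefficients in $\cals(\fh_n^2)$. Define linear maps $\cali(\bc,\cdot)$ on $\calr_n$ and $\cali'(\bc,\cdot)$ on $\calr_a\otimes\calr_b$ by
\[
\cali(\bc,S_\lam)=I(\bc,f_{e_\lam};1),\qquad\cali'(\bc,S_\lam\otimes S_\mu)=I(\bc,f_{e_\lam}\otimes f_{e_\mu};1).
\]
Since $\Den$ is $K_n$-invariant,
\begin{equation}\label{eq:Iphi}
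I(\bc,f_\varphi;t)=\sum_\mu\langle\varphi\rangle_\mu\,t^{|\mu|}\,\cali(\bc,S_\mu),
\end{equation}
and likewise on the endoscopic side. By Lemma \ref{lem:den}, the values of $\cali$ and $\cali'$ are rational functions of $x_1^{1/2},x_2^{1/2}$. They are regular at $x_i^{1/2}=\|\vp\|^{d_i/2}$.

\begin{Lem}\label{lem:interpolation}
For $\phi\in\calh(\calq_n)$, $\bc\in\calc^\circ$ and $x_i^{1/2}=\|\vp\|^{d_i/2}$, we have
\[
\Orb^\ka(\bc,\phi)=\epsilon(P)\rho(\bc)\,\cali(\bc,\wh\phi),\qquad
\SO(\bc,\phi^\ka)=\epsilon(P)\,\cali'(\bc,\wh\phi),
\]
where $\epsilon(P)=\eta(P(0)P(1))\,\|P(0)\|^{-d_1}\|P(1)\|^{-d_2}$.
\end{Lem}

\begin{proof}
We have $\phi_\lam(V)=\int_{\Iso(E^n,V)}\bfun_{L^n}(g)e_\lam(g^*g)\|g^*g\|^{N/2}d^\times g$. The projections of $g$ to $W_1$ and $W_2$ have Gram matrices $T_1=g^*Ag$ and $T_2=g^*(1-A)g$, and $\eta(W_{i,0})=\eta(T_i)$. Interchange the integrals and use Lemma \ref{lem:den} and \eqref{eq:stab}. This gives
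\[
e(H_V)\int_{H_V\bs H}\phi_\lam(h^{-1}V)\,dh
=\int_{\T_A\bs\Iso(E^n,V)}e_\lam(g^*g)\|g^*g\|^{N/2}\prod_{i=1}^2\frac{\eta(T_i)\Den(T_i;x_i)}{\|T_i\|^{d_i}}\,d^\times g .
\]
Now $\|g^*g\|^{N/2-d}=\|g^*g\|^n\chi^{-v(g^*g)}$. So the right side is $\epsilon(P)$ times the integral attached to $(V,A)$ in $I(\bc,f_{e_\lam};1)$. The classes in $\calo(\bc)$ that do not occur in $\calq_n$ contribute zero, by the last assertion of Lemma \ref{lem:den}. This proves the first formula.

The same computation in ranks $a$ and $b$ proves the second. Here $\epsilon(P)=\epsilon(P_a)\epsilon(P_b)$, and by Proposition \ref{prop:satake} the substitution $z''\mapsto-z''$ accounts for the sign $\eta(V_b)$ in $\cali'$.
\end{proof}

Theorem \ref{thm:main} is therefore a specialization of the following identity.

\begin{Thm}\label{thm:formal}
For all $r\in\calr_n$ and $\bc\in\calc^\circ$, we have $\rho(\bc)\,\cali(\bc,r)=\cali'(\bc,r)$ as functions of $x_1^{1/2}$ and $x_2^{1/2}$.
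\end{Thm}

\begin{Rem}\label{rem:leslie}
Let $d=0$ and let $q$ be odd. In the model of \cite{Les22}, the subspace $V$ corresponds to the product of the reflections fixing $V$ and $W_1$. The contraction of this element has the same eigenvalues as $2A-1$. The transfer factor there is $\rho(\bc)$ times the sign of the projection of $V_b$ to $W_1$, so it is $\eta(P_b(0))$ times ours. On $\calq_b$ we have $\eta(P_b(0))=\eta(V_b)$. With Leslie's transfer factor, the transfer of spherical functions is thus the inclusion $\calr_n\subset\calr_a\otimes\calr_b$, and the unit matches the unit. His non-split endoscopic data correspond to $\eta(P_a(0)P_a(1))=-1$ or $\eta(P_b(0)P_b(1))=-1$. For such $\bc$ our stable orbital integral is an empty sum, which gives his vanishing statement.
\end{Rem}

\begin{Rem}\label{rem:defect}
In rank one, Lemma \ref{lem:dentransform} gives $\Den(\al;x)=\sum_{j=0}^{v(\al)}(-x)^j$. The stable orbital integral of $\bfun_1$ at an eigenvalue $\al\in\vp\calo_F$ is then $\sum_{j=0}^{v(\al)}\theta^j$, with $\theta=-(-q)^{d_1}$. This is a combination of two characters of $\al$. Their ratio determines $d_1$, and it does not change if the transfer factor is multiplied by a character. For $a=b=1$, the theorem shows that $\Orb^\ka(\bc,\bfun_2)$ has this form, with the same $\theta$, in \emph{each} of the two eigenvalues. This is why both factors must carry the full defect.
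\end{Rem}

\section{Pairs of Hermitian matrices}\label{s:pairs}

In this section $F$ has characteristic zero.

\subsection{Operations that preserve matching}
Call a function on $\X_n^2$ \emph{admissible} if it is locally constant and has compact support on each set where $v(T_1)$ and $v(T_2)$ are fixed. Restrictions of elements of $\cals(\fh_n^2)$ are admissible. For admissible $f$, $k\in\zz$ and $\bc\in\calc$ with $P(0)\neq0$, put
\begin{align*}
J_k^+(\bc,f)&=\sum_{\calo(\bc)}\eta(V_b)\int f(g^*Ag,\,g^*g)\,\|g^*g\|^n\,d^\times g,\\
J_k^-(\bc,f)&=\sum_{\calo(\bc)}\eta(V_b)\int f(g^{-1}Ag^{*-1},\,g^*g)\,d^\times g .
\end{align*}
The integrals are over the $g\in\T_A\bs\Iso(E^n,V)$ with $v(g^*g)=k$, and they are locally constant in $\bc$. Write $f\sim_\pm f'$ if $\rho(\bc)J_k^\pm(\bc,f)=J_k^\pm(\bc,f')$ for all $k$ and $\bc$. Let $\iota_i$ and $\calf_i$ denote $\iota$ and the Fourier transform in the variable $T_i$.

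\begin{Prop}\label{prop:operations}
Let $f$ and $f'$ be admissible.
\begin{enumerate}
\item Each relation $\sim_\pm$ is preserved under multiplication by a function of $(v(T_1),v(T_2))$.
\item Each relation $\sim_\pm$ is preserved under exchanging $T_1$ and $T_2$.
\item If $f\sim_\pm f'$, then $\iota_if\sim_\mp\iota_if'$.
\end{enumerate}
Suppose in addition that $f$ and $f'$ are Schwartz functions.
\begin{enumerate}\setcounter{enumi}{3}
\item If $f\sim_\pm f'$, then $\calf_if\sim_\mp\calf_if'$.
\item We have $f\sim_+f'$ if and only if $\rho(\bc)I(\bc,f;t)=I(\bc,f';t)$ for all $\bc\in\calc^\circ$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) The data $\bc$ and $k$ determine both valuations.

For (2), (3) and (5), let $(A_1,Q)$ be $(\pm A^{-1},A)$ or $(A(1-A)^{-1},1-A)$, and let $\bc_1$ be the pair of polynomials attached to $A_1$. Writing the resultant as a product of differences of roots, we get
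\begin{equation}\label{eq:res}
\rho(\bc_1)\,\|\det Q\|^n=\rho(\bc)\,\|Q_a\|^a\|Q_b\|^b .
\end{equation}

(2) For $J^+$, the substitution $(V,A,g)\mapsto(V^A,A^{-1},g)$ exchanges the two arguments of $f$. It replaces $k$ by $k+v(A)$, multiplies $\eta(V_b)$ by $\eta(A_b)$, and multiplies the weight by $\|A\|^n$. The first two changes depend only on $\bc$ and are the same on both sides. The third is accounted for by \eqref{eq:res}. For $J^-$, use $(V,A,g)\mapsto(V^A,A,g^{*-1})$. It fixes $\bc$, replaces $k$ by $v(A)-k$, and multiplies both sides by $\eta(A_b)$. In (3) and (4) we may now take $i=1$.

(3) The definitions give $J_k^\mp(\bc,\iota_1f)=\|A\|^{-n}J_k^\pm(\bc_1,f)$ with $A_1=-A^{-1}$. Now use \eqref{eq:res}.

(4) For each $V$, choose a locally constant function $\omega$ on $\Iso(E^n,V)$ such that $\int_{\U(V)}\omega(hg)dh=1$ and $g\mapsto g^*g$ is proper on its support. Define $f_k^\pm\in\cals(\Herm(V))$ by
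\begin{align*}
f_k^+(A)&=\int_{v(g^*g)=k}f(g^*Ag,g^*g)\|g^*g\|^n\omega(g)\,d^\times g,\\
f_k^-(A)&=\int_{v(g^*g)=k}f(g^{-1}Ag^{*-1},g^*g)\,\omega(g)\,d^\times g .
\end{align*}
In the notation of Appendix \ref{s:appendix}, $J_k^\pm(\bc,f)=J(\bc,f_k^\pm)$. The map $A\mapsto g^*Ag$ from $\Herm(V)$ to $\fh_n$ has Jacobian $|g^*g|^n$, and its inverse transpose is $A\mapsto g^{-1}Ag^{*-1}$. Since $\eta(g^*g)=\eta(V)=(-1)^k$ on the domain of integration, it follows that
\[
\eta(V)^{n-1}\,\wh{f_k^\pm}=\eta(V)^{2n-1}(\calf_1f)_k^\mp=(-1)^k(\calf_1f)_k^\mp .
\]
The same sign $(-1)^k$ appears on the endoscopic side, so Theorem \ref{thm:wald} gives the claim. (Matching at the $\bc$ with $P(0)=0$ follows by local constancy.)

(5) The substitution $(V,A,g)\mapsto(V^{1-A},A(1-A)^{-1},g)$ turns the coefficients of $I(\bc,f;t)$ into the integrals $J_k^+(\bc_1,f)$. As in (2), the factors that arise agree on the two sides by \eqref{eq:res}. The pairs $\bc_1$ obtained in this way are dense, which suffices.
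\end{proof}

\subsection{The unit element}
For $f_2=e_0$ and $f_1$ a Hecke translate of $e_0$, the next proposition was proved by Leslie \cite{Les25} by a global method. Our proof follows the multiplier argument of \cite{MW}.

\begin{Prop}\label{prop:hermFL}
Let $r_1,r_2$ be symmetric Laurent polynomials in $w_1,\dots,w_n$. There are functions $f_i$ on $\X_n$ and $f_i'$ on $\X_a\times\X_b$ with Hironaka transform $r_i$, and $f_1\otimes f_2\sim_+f_1'\otimes f_2'$.
\end{Prop}

\begin{proof}
For $r_1=r_2=1$, this is Proposition \ref{prop:lieFL} restricted to $v(P(0))=0$. Fix $r_2$, and let $\mathcal M$ be the set of $r_1$ for which the claim holds. By Proposition \ref{prop:operations}(2), it suffices to show that $\mathcal M$, if non-empty, is stable under multiplication by all symmetric Laurent polynomials.

By Proposition \ref{prop:operations}(1), $\mathcal M$ is a graded subspace, so it is stable under $w\mapsto-w$. The operators $\calf_1\iota_1$ and $\iota_1\calf_1$ preserve $\sim_+$. By \eqref{eq:zetainv} and Lemma \ref{lem:FE},
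\[
\zeta^+(\wh{\iota f_1};w)=\frac{\ell(w^{-1})}{\ell(w)}\zeta^+(f_1;-w),\qquad
\zeta^+(\iota\wh{f_1};-w)=\frac{\ell(w)}{\ell(w^{-1})}\zeta^+(f_1;w).
\]
The first fraction is expanded in increasing total degree and the second in decreasing total degree. The same fractions appear on the endoscopic side. So $\mathcal M$ is stable under multiplication by their homogeneous components. We have
\[
\frac{\ell(w^{-1})}{\ell(w)}=\frac{(-q^{-1/2})^n}{w_1\cdots w_n}\exp\Bigl(\sum_{k\geq1}\frac{q^{-k/2}-q^{k/2}}{k}\sum_iw_i^k\Bigr).
\]
Hence the components of the two fractions generate $(w_1\cdots w_n)^{\pm1}$ and all power sums, and so the whole algebra.
\end{proof}

\begin{Prop}\label{prop:unit}
Theorem \ref{thm:formal} holds for $r=1$.
\end{Prop}

\begin{proof}
The series in Lemma \ref{lem:dentransform} is the product of the corresponding series in ranks $a$ and $b$. Apply Proposition \ref{prop:hermFL} to each homogeneous component and each coefficient in $x_1,x_2$. It shows that $\Den(T_1;x_1)\Den(T_2;x_2)$ is related by $\sim_+$ to its endoscopic version. Now use Proposition \ref{prop:operations}(5), and take the coefficient of $t^0$ in \eqref{eq:Iphi} with $\varphi=1$.
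\end{proof}

\section{Proof of Theorem \ref{thm:formal}}\label{s:proof}

\subsection{Characteristic zero}
By a \emph{Schwartz series} we mean a series in $x_1^{1/2},x_2^{1/2}$, with exponents bounded below, whose coefficients lie in $\cals(\fh_n^2)$. Fourier transforms and the relation $\sim_+$ are applied coefficient by coefficient. Let $\GL_n(E)$ act on Schwartz series by
\[
(g\cdot f)(T_1,T_2)=(q^n\chi)^{-2v(g)}f(g^*T_1g,\,g^*T_2g).
\]
A change of variable gives
\begin{equation}\label{eq:translate}
I(\bc,g\cdot f;t)=t^{-2v(g)}I(\bc,f;t).
\end{equation}
Given a Schwartz series $f$, consider the formal sum
\begin{equation}\label{eq:w}
x_1^{-v(B_1)}x_2^{-v(B_2)}\,(\iota_1\iota_2\wh f\,)(B_1,B_2),\qquad(B_1,B_2)\in\X_n^2 .
\end{equation}
If it is the restriction of a Schwartz series, we let $\bw f$ be the inverse Fourier transform of that series. This imitates the action of a Weyl element of $\U(n,n)$ on a tensor product of two degenerate principal series.

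\begin{Lem}\label{lem:wmatch}
If $f\sim_+f'$, and $\bw f$ and $\bw f'$ are defined, then $\bw f\sim_+\bw f'$.
\end{Lem}

\begin{proof}
By Proposition \ref{prop:operations}, both $\calf_1\calf_2$ and $\iota_1\iota_2$ preserve $\sim_+$. In the integral $J_k^+(\bc,\cdot)$ the valuations $v(B_1)$ and $v(B_2)$ are constant. So the first two factors of \eqref{eq:w} multiply both sides by the same monomial. Finally, the inverse Fourier transform differs from $\calf_1\calf_2$ by $(T_1,T_2)\mapsto(-T_1,-T_2)$. This map is induced by an element of $K_n$, so it does not change the integrals.
\end{proof}

\begin{Lem}\label{lem:wspherical}
For $g\in\GL_n(E)$ and a partition $\lam$, the series $\bw(g\cdot f_{e_\lam})$ is defined, and
\[
I(\bc,g\cdot f_{e_\lam};t)=t^{|\lam|-2v(g)}\,\cali(\bc,S_\lam),\qquad
I\bigl(\bc,\bw(g\cdot f_{e_\lam});t\bigr)=t^{2v(g)-|\lam|}\,\cali\bigl(\bc,\gamma(t)S_\lam\bigr).
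\]
The endoscopic versions hold with $\cali'$ and the same series $\gamma(t)$.
\end{Lem}

\begin{proof}
The first formula follows from \eqref{eq:translate} and \eqref{eq:Iphi}. Put $y_i=(-q)^{-n}x_i$, so that $y_1y_2=q^{-2n}\chi^2$. Then \eqref{eq:w} equals $y_1^{-v(B_1)}y_2^{-v(B_2)}\wh f(-B_1^{-1},-B_2^{-1})$.

Apply $\bw$ to $f(g^*T_1g,g^*T_2g)$. Each of the two Fourier transforms contributes a Jacobian $q^{4nv(g)}$, and the inversion contributes $(y_1y_2)^{2v(g)}$. The product of these factors is $(q^n\chi)^{4v(g)}$. Hence
\begin{equation}\label{eq:wg}
\bw(g\cdot f)=g^{*-1}\cdot\bw f
\end{equation}
whenever $\bw f$ is defined.

The Fourier transform of $f_{\psi_C}$ is $\sigma(B_1+C;x_1)\sigma(B_2+C;x_2)$. By \eqref{eq:nu},
\[
y_i^{-v(B)}\sigma(C-B^{-1};x_i)=y_i^{-\nu(C)}\sigma(g_C^{-1}Bg_C^{*-1}-C;x_i).
\]
The right side has Schwartz coefficients. Its inverse Fourier transform is
\[
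(q^{2n}y_i)^{-\nu(C)}\Den(g_C^*Tg_C;x_i)\,\psi_{-C}(g_C^*Tg_C).
\]
Multiplying these expressions for $i=1,2$, we get
\begin{equation}\label{eq:wC}
\bw f_{\psi_C}=g_C\cdot f_{\psi_{-C}} .
\end{equation}
Now expand $e_\lam=\sum m_\lam(C)\psi_C$. By \eqref{eq:wg}, \eqref{eq:wC}, \eqref{eq:translate}, \eqref{eq:Iphi} and \eqref{eq:Gamma},
\[
I\bigl(\bc,\bw(g\cdot f_{e_\lam});t\bigr)=t^{2v(g)-|\lam|}\sum_\mu\Gamma_{\lam\mu}(t)\,\cali(\bc,S_\mu).
\]
The second formula then follows from \eqref{eq:eigen}. On the endoscopic side we argue in each factor. By \eqref{eq:gamma}, the product of the series $\gamma(t)$ in ranks $a$ and $b$ is the series $\gamma(t)$ in rank $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:formal} in characteristic zero]
Suppose that the theorem holds for some $r\in\calr_n$ with $r(-z)=(-1)^kr(z)$. We show that it holds for every $\gamma_jr$. Write
\[
r=\sum_\lam c_\lam S_\lam=\sum_{\lam',\lam''}c_{\lam'\lam''}\,S_{\lam'}\otimes S_{\lam''}.
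\]
By \eqref{eq:eigen}, only terms with $|\lam|\equiv k$ and $|\lam'|+|\lam''|\equiv k\pmod 2$ occur. Choose $g_\lam\in\GL_n(E)$ and $g_{\lam'\lam''}\in\GL_a(E)\times\GL_b(E)$ with
\[
2v(g_\lam)=|\lam|-k,\qquad2v(g_{\lam'\lam''})=|\lam'|+|\lam''|-k,
\]
and put
\[
f=\sum c_\lam\,g_\lam\cdot f_{e_\lam},\qquad f'=\sum c_{\lam'\lam''}\,g_{\lam'\lam''}\cdot(f_{e_{\lam'}}\otimes f_{e_{\lam''}}).
\]
Lemma \ref{lem:wspherical} gives $I(\bc,f;t)=t^k\cali(\bc,r)$ and $I(\bc,f';t)=t^k\cali'(\bc,r)$. So $f\sim_+f'$ by Proposition \ref{prop:operations}(5), and then $\bw f\sim_+\bw f'$ by Lemma \ref{lem:wmatch}. By Lemma \ref{lem:wspherical} and Proposition \ref{prop:operations}(5) again, this says that
\[
\rho(\bc)\,\cali\bigl(\bc,\gamma(t)r\bigr)=\cali'\bigl(\bc,\gamma(t)r\bigr)\qquad(\bc\in\calc^\circ).
\]
Comparing coefficients of $t$ proves the theorem for $\gamma_jr$, which is again even or odd. Starting from Proposition \ref{prop:unit}, we obtain the theorem for all monomials in the $\gamma_j$. These span $\calr_n$.
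\end{proof}

\subsection{Positive characteristic}
We use the method of close local fields; see \cite{BI} for its application to the standard endoscopic fundamental lemma. Let $F$ have characteristic $p$, and fix $\bc\in\calc^\circ$ and a partition $\lam$. For every $j$ there are a $p$-adic field $F'$ and an isomorphism $\calo_F/\vp^j\cong\calo_{F'}/\vp'^j$ that takes $\vp$ to a uniformizer $\vp'$. We show that, for large $j$, the identity of Theorem \ref{thm:formal} for $\bc$ and $S_\lam$ is an instance of the same identity over $F'$.

First, by \eqref{eq:denfinite} and \eqref{eq:Gamma}, the value of $\Den$ on a given type and each $\Gamma_{\mu\mu'}$ are computed by Fourier analysis on a finite quotient of $\fh_n^+$. They do not depend on $\psi$. So any finite number of them agree for $F$ and $F'$ when $j$ is large. The same is then true of the $S_\mu$. Indeed, an expression for $S_\mu$ as a polynomial in the coefficients of $\gamma(t)$ can be verified from $S_0=1$ and finitely many coefficients of \eqref{eq:eigen}. This applies in ranks $n$, $a$ and $b$. Hence $S_\lam$ has the same expansion in the basis $S_{\lam'}\otimes S_{\lam''}$ for both fields.

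Next we write the integrals as finite sums. Let $\cala=F[X]/(P)=\prod_i\cala_i$, where the $\cala_i$ are fields with uniformizers $\pi_i$. Let $\al$ be the class of $X$, and put $\fO=\calo_\cala\otimes\calo_E$. Each $(V,A)\in\calo(\bc)$ is isomorphic to $\cala\otimes E$, with $A=\al$ and with the form $\Tr(\delta\bar yy')$ for some $\delta\in\cala^\times$. For a lattice $M$, write $M_\delta$ for its Gram matrix under this form.

The integral over $\T_A\bs\Iso(E^n,V)$ is a weighted sum over lattices modulo $\T_A$. After scaling by $(\cala\otimes E)^\times$ we may assume that $\fO M=\fO$. The norm $\fO^\times\to\calo_\cala^\times$ is surjective, and its kernel is the maximal compact subgroup of $\T_A$. Hence
\[
\cali(\bc,S_\lam)=\bigl(\|\vp\|^n/\chi\bigr)^{|\lam|}\sum_\delta\eta(V_b)\sum_M\Den(M_{\delta\al};x_1)\Den(M_{\delta(1-\al)};x_2).
\]
Here $\delta$ runs over the elements $(\pi_i^{m_i})_i$ with $m_i\in\zz$. The inner sum is over the lattices $M$ such that $\fO M=\fO$ and $M_\delta$ has type $\lam$.

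Choose $k\geq\lam_1$ such that $\vp^k\al$ is integral, and let $k'$ be the valuation of its discriminant. In a non-zero term $M_{\delta\al}$ is integral, so $\al M\subset\vp^{-\lam_1}M$. Thus $M$ is stable under $\vp^k\al$, and
\[
\vp^{k'}\fO\subset M\subset\fO.
\]
The type of $M_\delta$ now bounds the $m_i$, and so it bounds the types of $M_{\delta\al}$ and $M_{\delta(1-\al)}$. Suppose that $j$ exceeds a suitable bound depending only on $n,\lam,k,k',v(P(0))$ and $v(P(1))$. Then the sum depends only on the $\calo_F/\vp^j$-algebra $\calo_\cala/\vp^j$, its decomposition according to $(P_a,P_b)$, and the images of the $\pi_i$ and of $\vp^k\al$. The same holds for $\rho(\bc)$ and for each $\cali'(\bc,S_{\lam'}\otimes S_{\lam''})$.

These data can be realized over $F'$. Each $\calo_{\cala_i}$ is generated over $\calo_F$ by one element. Lift its minimal polynomial, modulo $\vp^j$, to a monic polynomial over $\calo_{F'}$. For $j\geq2$ the resulting ring is local, and its maximal ideal is principal by Nakayama's lemma. It is therefore a discrete valuation ring. We obtain an \'etale $F'$-algebra $\cala'$ with $\calo_{\cala'}/\vp'^j\cong\calo_\cala/\vp^j$. Lift $\vp^k\al$ to an element $\vp'^k\al'$, and let $\bc'$ be the pair of characteristic polynomials of $\al'$. For large $j$, the valuations above are the same for $\bc'$ as for $\bc$. The identity for $(F',\bc')$ is then the identity for $(F,\bc)$. This completes the proof of Theorems \ref{thm:formal} and \ref{thm:main}. \qed

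\appendix

\section{Unitary Lie algebras}\label{s:appendix}

Here $F$ has characteristic zero. Let $f=(f_V)$ be a family of functions $f_V\in\cals(\Herm(V))$, indexed by the two Hermitian spaces of dimension $n$. For $\bc\in\calc$, put
\[
J(\bc,f)=\sum_{\calo(\bc)}\eta(V_b)\int_{\T_A\bs\U(V)}f_V(h^{-1}Ah)\,dh .
\]
Define $J(\bc,f')$ in the same way for a family $f'$ of Schwartz functions on the four spaces $\Herm(V_a)\times\Herm(V_b)$. We say that $f$ and $f'$ \emph{match} if $\rho(\bc)J(\bc,f)=J(\bc,f')$ for all $\bc\in\calc$.

\begin{Thm}[Waldspurger]\label{thm:wald}
Every $f$ matches some $f'$ supported on the component where $V_a$ and $V_b$ are split. If $f$ matches any family $f'$, then $(\eta(V)^{n-1}\wh f_V)$ matches $(\eta(V_a)^{a-1}\eta(V_b)^{b-1}\wh{f'}_{V_a,V_b})$.
\end{Thm}

We explain how this follows from the usual statement. By \cite{Wal97}, together with \cite{Ngo,Wal06}, endoscopic transfers exist for reductive Lie algebras over every $p$-adic field. Moreover, the transfer relation is preserved when each function is replaced by its Fourier transform times the Weil index of its Lie algebra. For unitary groups this is recalled and reproved in \cite{Xiao}.

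Up to a constant depending on $V$, the Langlands--Shelstad transfer factor is $\rho(\bc)\eta(V_b)$; see \cite[\S3]{Xiao} or \cite[Appendix A]{Les22}. Suppose that $V$ has diagonal Gram matrix with entries $s_i$. Then $\frac12\tr A^2$ is the sum of $n$ copies of a fixed form in one variable and the norm form of $E$ scaled by $s_i/s_j$ for each $i<j$. Its Weil index is therefore $\gamma_\psi^n\,\eta(V)^{n-1}$, with $\gamma_\psi$ independent of $V$ and $n$. Now transfer each $f_V$ to the split endoscopic Lie algebra. Transfer each $\eta(V_b)f'_{V_a,V_b}$ to the same Lie algebra, viewed as its quasi-split inner form. Applying the usual statement to these transfers gives the theorem.

The next result is the fundamental lemma for unitary Lie algebras. We need it in every residue characteristic, so we include a short deduction from Theorem \ref{thm:wald}. The idea of deducing the fundamental lemma from Fourier compatibility is due to Kazhdan and Varshavsky \cite{KV}.

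\begin{Prop}\label{prop:lieFL}
The functions $\bfun_{\fh_n^+}$ and $\bfun_{\fh_a^+}\otimes\bfun_{\fh_b^+}$, extended by zero to the non-split spaces, match.
\end{Prop}

\begin{proof}
We argue by induction on $n$, allowing the trivial cases $a=0$ and $b=0$. Let $a,b\geq1$, and let $\delta(\bc)$ be the difference of the two sides. It vanishes unless $P$ has integral coefficients.

Each side is a weighted count of self-dual lattices with a self-adjoint endomorphism. If $P$ is a product of two non-constant factors that are coprime modulo $\vp$, these lattices split orthogonally. Both counts then factor, and so does $\rho(\bc)$. By induction, $\delta(\bc)=0$ unless $P$ is a power of an irreducible polynomial modulo $\vp$. Write $a/b=a'/b'$ in lowest terms. On the support of $\delta$ we then have
\[
\tau(A_a,A_b):=b'\tr A_a-a'\tr A_b\in\vp\calo_F .
\]

By Theorem \ref{thm:wald}, there is a function $f'$ on $\fh_a\times\fh_b$ with $J(\bc,f')=\delta(\bc)$. Since the lattices $\fh_m^+$ are self-dual, we also have $J(\bc,\wh{f'})=\delta(\bc)$. The function $(\psi(\vp^{-1}\tau)-1)f'$ matches $0$, and hence so does its Fourier transform. Thus $\delta$ is invariant under the translation of $(A_a,A_b)$ by the scalars $\vp^{-1}(b',-a')$, whenever both points lie in $\calc$. One of $a',b'$ is a unit, so this translation takes integral polynomials to non-integral ones. Hence $\delta$ vanishes on a dense set. Being locally constant, it is zero.
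\end{proof}

\begin{thebibliography}{Wal06}

\bibitem[BI26]{BI} S. Bartling and K. Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.

\bibitem[HL26]{HL} T. Hameister and S. Leslie, \emph{Relative Hitchin fibrations and endoscopy for unitary Friedberg--Jacquet varieties}, arXiv:2610.30366.

\bibitem[Hir98]{Hir98} Y. Hironaka, \emph{Local zeta functions on Hermitian forms and its application to local densities}, J. Number Theory \textbf{71} (1998).

\bibitem[Hir99]{Hir99} Y. Hironaka, \emph{Spherical functions and local densities on Hermitian forms}, J. Math. Soc. Japan \textbf{51} (1999).

\bibitem[Hir16]{Hir16} Y. Hironaka, \emph{Harmonic analysis on the space of $p$-adic unitary hermitian matrices, including dyadic case}, arXiv:1602.06127.

\bibitem[HK12]{HK1} Y. Hironaka and Y. Komori, \emph{Spherical functions on the space of $p$-adic unitary hermitian matrices}, arXiv:1207.6189.

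\bibitem[HK14]{HK2} Y. Hironaka and Y. Komori, \emph{Spherical functions on the space of $p$-adic unitary hermitian matrices II, the case of odd size}, arXiv:1403.3748.

\bibitem[Jac62]{Jac62} R. Jacobowitz, \emph{Hermitian forms over local fields}, Amer. J. Math. \textbf{84} (1962).

\bibitem[Jac03]{Jac03} H. Jacquet, \emph{Smooth transfer of Kloosterman integrals}, Duke Math. J. \textbf{120} (2003).

\bibitem[KV12]{KV} D. Kazhdan and Y. Varshavsky, \emph{On endoscopic transfer of Deligne--Lusztig functions}, Duke Math. J. \textbf{161} (2012).

\bibitem[Kot83]{Kot} R. Kottwitz, \emph{Sign changes in harmonic analysis on reductive groups}, Trans. Amer. Math. Soc. \textbf{278} (1983).

\bibitem[Les19]{Les25} S. Leslie, \emph{The endoscopic fundamental lemma for unitary Friedberg--Jacquet periods}, arXiv:1911.07907.

\bibitem[Les20]{Les22} S. Leslie, \emph{On the stabilization of relative trace formulae: descent and the fundamental lemma}, arXiv:2006.04993.

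\bibitem[Les24]{Les24} S. Leslie, \emph{Symmetric varieties for endoscopic groups}, arXiv:2401.09156.

\bibitem[LXZ25]{LXZ} S. Leslie, J. Xiao and W. Zhang, \emph{Unitary Friedberg--Jacquet periods and their twists: fundamental lemmas}, arXiv:2503.09500.

\bibitem[MW26]{MW} Z. Mao and C. Wan, \emph{A local Fourier-transform proof of Offen's spherical transfer theorem}, arXiv:2610.40819.

\bibitem[Ng\^o10]{Ngo} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES \textbf{111} (2010), 1--169.

\bibitem[Wal97]{Wal97} J.-L. Waldspurger, \emph{Le lemme fondamental implique le transfert}, Compositio Math. \textbf{105} (1997).

\bibitem[Wal06]{Wal06} J.-L. Waldspurger, \emph{Endoscopie et changement de caract\'eristique}, J. Inst. Math. Jussieu \textbf{5} (2006).

\bibitem[Wei64]{Weil} A. Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964).

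\bibitem[Xia18]{Xiao} J. Xiao, \emph{Endoscopic transfer for unitary Lie algebras}, arXiv:1802.07624.

\end{thebibliography}

\end{document}
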